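\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\SAut}{\operatorname{SAut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Sq}{\operatorname{Sq}}
\newcommand{\Adj}{\operatorname{Adj}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\Z}{\mathbb Z}

\newtheorem{theorem}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\title{On property (T) for $\Aut(F_n)$ in rank at least $31$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short, computer-free proof that $\Aut(F_n)$ has Kazhdan's property~(T) for every $n\geqslant 31$, with an explicit Kazhdan constant. Earlier computer-free proofs apply to sufficiently large, unspecified~$n$.

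This recovers the theorem of Kaluba, Kielak and Nowak only in part. Their computer-assisted proof also covers $6\leqslant n\leqslant 30$, and ours does not.
\end{abstract}

\section{Introduction}

Abelianisation maps $\Aut(F_n)$ onto $\GL_n(\Z)$, which has Kazhdan's property~(T) once $n\geqslant 3$. Whether $\Aut(F_n)$ itself has the property was a long-standing question, made prominent by its consequences for the product replacement algorithm \cite{LP}.

The answer is now known in every rank. It is negative for $n=2$ and $n=3$ \cite{McC,GL}. Kaluba, Nowak and Ozawa \cite{KNO} showed that it is positive for $n=5$. Kaluba, Kielak and Nowak \cite{KKN} then treated all $n\geqslant 6$, and Nitsche \cite{N1} treated $n=4$.

The three positive results descend from a characterisation due to Ozawa \cite{Oz}. Let $S$ be a finite symmetric generating set of a group, and let
\begin{equation}\label{eq:laplacian}
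\Delta=\sum_{s\in S}(1-s)=\frac12\sum_{s\in S}(1-s)^*(1-s)
\end{equation}
be its Laplacian. The group has property~(T) exactly when $\Delta^2-\lambda\Delta$ is a sum of squares in the real group ring for some $\lambda>0$. In \cite{KKN} the required squares are found by numerical optimisation and certified by machine. They are supported on a ball with several thousand elements.

\medskip
We prove the following by hand (see also Theorem~\ref{thm:long}).

\begin{theorem}\label{thm:main}
If $n\geqslant 31$, then $\Aut(F_n)$ has property~(T).
\end{theorem}

\noindent
\emph{This falls short of the theorem of \cite{KKN}.} For the ranks $6\leqslant n\leqslant 30$ we know of no proof that avoids the computer. Remark~\ref{rmk:remaining} identifies the inequality that is missing. The proof of Theorem~\ref{thm:main} uses only Nielsen's generators of $\Aut(F_n)$ and elementary facts about Hilbert spaces.

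\medskip
Fix a basis $a_1,\dots,a_n$ of $F_n$. The elements $a_i^{\pm1}$ are called \emph{letters}, and we write $\bar a=a^{-1}$. Letters are \emph{independent} if they come from pairwise different basis elements. For independent $a$ and $b$, let $E_{ab}$ be the automorphism
\[
E_{ab}\colon a\mapsto a\bar b
\]
that fixes all letters other than $a$ and $\bar a$. Thus $E_{ab}^{-1}=E_{a\bar b}$. From now on $S$ is the set of these $4n(n-1)$ transvections, and $W$ is the finite group of automorphisms that permute the letters. By Nielsen's theorem, $S\cup W$ generates $\Aut(F_n)$ \cite[Section~3.2]{MKS}.

We apply $\Delta$ only to vectors $v$ fixed by $W$. For such a vector, $\|\Delta v\|^2$ is bounded below by a combination of seven inner products. Two automorphisms of $F_3$, of orders $2$ and $3$, reduce the problem to showing that a single number $m$ is small. They also exhibit $m$ as the inner product of one fixed vector with each of $2(n-2)$ nearly orthogonal vectors. The Cauchy--Schwarz inequality then finishes the proof.

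\medskip
The closest earlier results are the computer-free proofs of Nitsche \cite{N2} and of Sauer and Schesler \cite{SS}. Both pass to a limit as $n\to\infty$, and neither statement names a rank, although Nitsche notes that one could be extracted from his argument.

Several of our ingredients are borrowed, and we reprove them all.
\begin{itemize}
\item The splitting of $\Delta^2$ in Section~\ref{sec:square} and the positivity of commuting products come from \cite{KKN}. The combination $\Adj+2\Op$ occurs in their Method~II.
\item Symmetrisation under $W$ goes back to \cite{KNO}, and the reduction to a base point fixed by $W$ is due to Nitsche \cite{N1}.
\item The relation behind Lemma~\ref{lem:simplex} is central in \cite{N2} and is called \emph{absorption} in \cite{SS}. Our averages over a varying letter are finite versions of the Ces\`aro means of \cite{N2} and the weak limits of \cite{SS}.
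\end{itemize}
As far as we know, Lemmas~\ref{lem:alpha} and~\ref{lem:m} are new. They are what allows us to stay in finite rank.

\section{Symmetric vectors}

We write $\kappa_n$ for the Kazhdan constant of $\Aut(F_n)$ with respect to $S\cup W$. It is the infimum of $\max_{g\in S\cup W}\|g\xi-\xi\|$ over all unit vectors $\xi$ in unitary representations without non-zero invariant vectors. Property~(T) means that $\kappa_n>0$.

For $w\in W$ we have $wE_{ab}w^{-1}=E_{w(a)w(b)}$. Hence the element $\Delta$ defined by \eqref{eq:laplacian} commutes with $W$.

\begin{lem}\label{lem:reduction}
Let $\lambda>0$. Suppose that
\begin{equation}\label{eq:goal}
\|\Delta v\|^2\geqslant\lambda\langle\Delta v,v\rangle
\end{equation}
for every $W$-invariant vector $v$ in every unitary representation of $\Aut(F_n)$. Then
\[
\kappa_n^2\geqslant\frac{\lambda}{2n(n-1)+\lambda}.
\]
\end{lem}

\begin{proof}
Let $H$ be a representation without non-zero invariant vectors. The positive operator $\Delta$ preserves the subspace $H^W$ of $W$-invariant vectors and its orthogonal complement. By \eqref{eq:goal}, its spectrum on $H^W$ lies in $\{0\}\cup[\lambda,\infty)$. A vector of $H^W$ killed by $\Delta$ is fixed by $S\cup W$, and so is zero. Therefore $\Delta\geqslant\lambda$ on $H^W$.

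Let $\xi$ be a unit vector moved at most $\varepsilon$ by each element of $S\cup W$. Its average $v$ over $W$ is its orthogonal projection to $H^W$, and $\|\xi-v\|\leqslant\varepsilon$. Thus
\[
\lambda(1-\varepsilon^2)\leqslant\lambda\|v\|^2\leqslant\langle\Delta v,v\rangle
\leqslant\langle\Delta\xi,\xi\rangle\leqslant 2n(n-1)\varepsilon^2. \qedhere
\]
\end{proof}

\section{Expanding the square}\label{sec:square}

\paragraph{The setting}
Let $n\geqslant4$, and fix a $W$-invariant vector $v$ in a unitary representation of $\Aut(F_n)$. We regard the Hilbert space as real, taking real parts of inner products. Put
\[
v_{ab}=E_{ab}v-v.
\]
Then $wv_{ab}=v_{w(a)w(b)}$ for $w\in W$, so all the $v_{ab}$ have the same length. If this length is zero, then \eqref{eq:goal} is trivial. We therefore rescale so that
\[
\|v_{ab}\|=1,\qquad\text{and hence}\qquad\langle\Delta v,v\rangle=2n(n-1).
\]

\paragraph{The inner products}
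The group $W$ is transitive on tuples of independent letters of a given length. So the following numbers do not depend on the choice of letters.

\begin{dfn}
For independent letters $a,b,c,d$ we set
\begin{align*}
\gamma&=\langle v_{ab},v_{cb}\rangle,&
\rho&=\langle v_{ab},v_{ac}\rangle,&
\mu&=\langle v_{ab},v_{bc}\rangle,&
\omega&=\langle v_{ab},v_{cd}\rangle,\\
\gamma'&=\langle v_{ab},v_{c\bar b}\rangle,&
\rho'&=\langle v_{ab},v_{\bar ac}\rangle,&
\mu'&=\langle v_{ab},v_{\bar bc}\rangle,
\end{align*}
and
\[
\alpha=\gamma+\gamma'+\rho+\rho'+2\mu+2\mu'.
\]
\end{dfn}

\begin{lem}\label{lem:commuting}
For independent letters $a,b,c,d$ we have
\begin{gather*}
\|(1-E_{cb})v_{ab}\|^2=2(\gamma+\gamma'),\\
\|(1-E_{\bar ac})v_{ab}\|^2=4\rho',\qquad
\|(1-E_{cd})v_{ab}\|^2=4\omega.
\end{gather*}
In particular, $\rho'\geqslant0$ and $\omega\geqslant0$.
\end{lem}

\begin{proof}
Each of $E_{cb}$, $E_{\bar ac}$ and $E_{cd}$ commutes with $E_{ab}$. If $x$ and $y$ commute, then
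\[
\|(1-x)(1-y)v\|^2=\big\langle(x+x^{-1}-2)v,\ (y+y^{-1}-2)v\big\rangle.
\]
For $y=E_{ab}$ the second entry is $v_{ab}+v_{a\bar b}$, and the first entry has the same form. Expanding gives the three formulae.
\end{proof}

\begin{lem}\label{lem:square}
We have
\[
\|\Delta v\|^2\geqslant 2(n-2)\big(\alpha+4(n-3)\omega\big)\langle\Delta v,v\rangle.
\]
\end{lem}

\begin{proof}
For a two-element subset $e=\{i,j\}$ of $\{1,\dots,n\}$, let $u_e$ be the sum of the eight vectors $v_{ab}$ whose two letters come from $a_i$ and $a_j$. Then $\Delta v=-\sum_e u_e$. Hence
\[
\|\Delta v\|^2=\Sq+\Adj+\Op,
\]
where the three terms are the sums of $\langle u_e,u_f\rangle$ over ordered pairs $(e,f)$ with $|e\cap f|=2$, $1$ and $0$, respectively. Moreover,
\[
2\Sq+\Adj=\sum_{i=1}^n\Big\|\sum_{e\ni i}u_e\Big\|^2\geqslant0,
\]
and so $\|\Delta v\|^2\geqslant\frac12\Adj+\Op$.

If $|e\cap f|=1$, then among the $64$ terms of $\langle u_e,u_f\rangle$ each of $\gamma,\gamma',\rho,\rho'$ occurs $8$ times and each of $\mu,\mu'$ occurs $16$ times. So $\langle u_e,u_f\rangle=8\alpha$. If $e\cap f=\varnothing$, then $\langle u_e,u_f\rangle=64\omega$. Counting pairs gives
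\[
\Adj=8n(n-1)(n-2)\alpha,\qquad \Op=16n(n-1)(n-2)(n-3)\omega.
\]
The claim follows, since $\langle\Delta v,v\rangle=2n(n-1)$.
\end{proof}

\section{Proving the spectral gap}

It remains to bound $\alpha$ from below, up to a multiple of $\omega$. We do this in terms of the number
\[
m=1-\gamma-\gamma'-2\rho.
\]

\subsection{Three letters}

Every basis of $F_n$ is the image of the standard one under some automorphism $g$, and we attach to it the vector $gv$. Since $v$ is fixed by $W$, this vector does not change when elements of the basis are reordered or inverted. Applying an automorphism to the basis applies it to the vector.

Fix independent letters $a,b,c$. Write $[\,\cdot,\cdot,\cdot\,]$ for the vector attached to a basis of $\langle a,b,c\rangle$, completed by the remaining standard generators. Put $x=E_{ac}$ and consider the seven vectors
\begin{align*}
p_0&=v=[a,\,b,\,c],& xp_0&=[a\bar c,\,b,\,c],\\
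p_1&=E_{bc}v=[a,\,b\bar c,\,c],& xp_1&=[a\bar c,\,b\bar c,\,c],\\
p_2&=E_{cb}v=[a,\,b,\,c\bar b],& xp_2&=[a\bar c,\,b,\,c\bar b],\\
q&=E_{ab}v=[a\bar b,\,b,\,c].
\end{align*}
We use two automorphisms, both fixing the remaining generators:
\[
\iota\colon(a,b,c)\mapsto(a,\,b\bar c,\,\bar c),\qquad
\theta\colon(a,b,c)\mapsto(a\bar b,\,c\bar b,\,\bar b).
\]
By substitution,
\begin{equation}\label{eq:iota}
\iota p_0=p_1,\qquad \iota p_2=p_2,\qquad \iota x\iota^{-1}=x^{-1}.
\end{equation}
Since $\theta(a\bar c)=a$, $\theta(b\bar c)=c$ and $\theta(a\bar b)=a\bar c$, we also have
\[
\theta q=xp_2,\qquad \theta(xp_0)=p_2,\qquad \theta p_1=q,\qquad \theta(xp_1)=p_0.
\]
As $\theta$ acts isometrically, it follows that
\begin{align}
\|xp_2-p_2\|^2&=\|q-xp_0\|^2=\|v_{ab}-v_{ac}\|^2=2-2\rho,\label{eq:d1}\\
\|xp_2-q\|^2&=\|q-p_1\|^2=\|v_{ab}-v_{bc}\|^2=2-2\mu,\label{eq:d2}\\
\|xp_2-p_0\|^2&=\|q-xp_1\|^2.\label{eq:d3}
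\end{align}
Finally, applying $x^{-1}$ gives
\begin{equation}\label{eq:d4}
\|xp_1-p_0\|^2=\|v_{bc}-v_{a\bar c}\|^2=2-2\gamma'.
\end{equation}

\begin{lem}\label{lem:alpha}
We have $\alpha\geqslant\frac12+\rho'-\frac32m$.
\end{lem}

\begin{proof}
Let $h=\|(1-x)v_{cb}\|^2$. We have $(1-x)p_2=(1-x)v+(1-x)v_{cb}$ and $(1-x)^*(1-x)v=-v_{ac}-v_{a\bar c}$. Taking squared norms in the first identity and using \eqref{eq:d1}, we obtain
\[
2-2\rho=1-2(\mu+\mu')+h.
\]
Therefore
\begin{equation}\label{eq:alpha}
\alpha=\gamma+\gamma'+3\rho+\rho'-1+h.
\end{equation}

By \eqref{eq:iota}, the automorphism $\iota$ takes $(1-x)v_{cb}=(1-x)(p_2-p_0)$ to $(1-x^{-1})(p_2-p_1)$. So both $(1-x)(p_2-p_0)$ and $(1-x)(p_2-p_1)$ have squared norm $h$. Their difference is $(1-x)v_{bc}$, whose squared norm is $2(\gamma+\gamma')$ by Lemma~\ref{lem:commuting}. The triangle inequality gives $2(\gamma+\gamma')\leqslant4h$, and \eqref{eq:alpha} becomes
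\[
\alpha\geqslant\tfrac32(\gamma+\gamma')+3\rho+\rho'-1=\tfrac12+\rho'-\tfrac32m. \qedhere
\]
\end{proof}

\begin{lem}\label{lem:m}
Let $a,b,c$ be independent letters, and let $t=v_{bc}+v_{cb}$. Then
\[
\|t\|^2=3\qquad\text{and}\qquad\big\langle(E_{ac}-1)t,\ v_{ab}\big\rangle=m.
\]
\end{lem}

\begin{proof}
By \eqref{eq:iota} we have $\|v_{cb}-v_{bc}\|=\|p_2-p_1\|=\|p_2-p_0\|=1$. The parallelogram law gives $\|t\|^2=3$.

Since $\|q\|=\|p_0\|$, every vector $z$ satisfies
\[
2\langle z,v_{ab}\rangle=\|z-p_0\|^2-\|z-q\|^2.
\]
Apply this to each term of $xt=xp_1+xp_2-2xp_0$. The two distances in \eqref{eq:d3} cancel, and \eqref{eq:d1}, \eqref{eq:d2} and \eqref{eq:d4} leave
\[
2\langle xt,v_{ab}\rangle=(2-2\gamma')-(2-2\mu)-2\big(1-(2-2\rho)\big).
\]
Thus $\langle xt,v_{ab}\rangle=1-\gamma'+\mu-2\rho$. Subtracting $\langle t,v_{ab}\rangle=\mu+\gamma$ gives $m$.
\end{proof}

\subsection{Varying a letter}

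\begin{lem}\label{lem:simplex}
For independent letters $a,b,c$ we have
\[
\|(1-E_{ac})v_{ab}\|^2\leqslant\frac{2(n-2)}{n-3}+8\sqrt\omega.
\]
\end{lem}

\begin{proof}
Write $u=v_{ab}$, and let $d$ be a fourth independent letter. Letting the second index run over the $n-2$ generators independent of $a$ and $b$ produces $n-2$ unit vectors of the form $E_{ac}u$. By symmetry, any two of them have inner product $\langle E_{ac}u,E_{ad}u\rangle$. Their sum has non-negative squared norm, so
\[
\langle E_{ac}u,E_{ad}u\rangle\geqslant-\frac1{n-3}.
\]

Now $E_{ad}^{-1}E_{ac}=E_{cd}E_{ac}E_{cd}^{-1}$, as both sides send $a$ to $ad\bar c$ and fix the other generators. Hence the inner product above equals $\langle E_{ac}u',u'\rangle$, where $u'=E_{cd}^{-1}u$. By Lemma~\ref{lem:commuting}, the unit vectors $u$ and $u'$ are at distance $2\sqrt\omega$. Therefore
\[
\langle E_{ac}u,u\rangle\geqslant-\frac1{n-3}-4\sqrt\omega.
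\]
This is the claim, since $\|(1-E_{ac})u\|^2=2-2\langle E_{ac}u,u\rangle$.
\end{proof}

\begin{prop}\label{prop:msmall}
We have
\[
m^2\leqslant\frac3{n-3}+\frac{12\sqrt\omega+6\rho'}{n-2}+12\omega.
\]
\end{prop}

\begin{proof}
Fix $b$ and $c$, and let $a$ run over the $N=2(n-2)$ letters independent of both. Put
\[
y_a=(E_{ac}^{-1}-1)v_{ab}.
\]
The vector $t$ of Lemma~\ref{lem:m} does not depend on $a$, and $\langle t,y_a\rangle=m$ for every $a$. By the Cauchy--Schwarz inequality,
\[
N^2m^2\leqslant3\Big\|\sum_a y_a\Big\|^2.
\]
The automorphisms $E_{ac}$ commute with one another. So for $a'\neq a$ we have
\[
\langle y_a,y_{a'}\rangle=\big\langle(E_{a'c}-1)v_{ab},\ (E_{ac}-1)v_{a'b}\big\rangle.
\]
By Lemma~\ref{lem:commuting}, this is at most $4\rho'$ if $a'=\bar a$, and at most $4\omega$ otherwise. Lemma~\ref{lem:simplex} bounds $\|y_a\|^2=\|(1-E_{ac})v_{ab}\|^2$. Altogether,
\[
m^2\leqslant\frac3N\left(\frac N{n-3}+8\sqrt\omega+4\rho'+4(N-2)\omega\right),
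\]
which implies the statement.
\end{proof}

\section{Applications}

\subsection{Property (T) in rank at least \texorpdfstring{$31$}{31}}

\begin{prop}\label{prop:final}
If $n\geqslant31$, then $\alpha+111\,\omega\geqslant\frac1{168}$.
\end{prop}

\begin{proof}
For $n\geqslant31$, Proposition~\ref{prop:msmall} gives
\[
\tfrac94m^2\leqslant\tfrac{27}{112}+\sqrt\omega+\rho'+27\omega.
\]
Since $(3m-1)^2\geqslant0$, we have $\frac32m\leqslant\frac14+\frac94m^2$. Lemma~\ref{lem:alpha} now yields
\[
\alpha\geqslant\tfrac14+\rho'-\tfrac94m^2\geqslant\tfrac1{112}-\sqrt\omega-27\omega.
\]
Finally, $\sqrt\omega\leqslant\frac1{336}+84\omega$ by the inequality of arithmetic and geometric means.
\end{proof}

\begin{thm}\label{thm:long}
Let $n\geqslant31$. Then $\Aut(F_n)$ has property~(T), and
\[
\kappa_n\geqslant\frac1{14\sqrt n}.
\]
The groups $\SAut(F_n)$ and $\Out(F_n)$ have property~(T) as well.
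\end{thm}

\begin{proof}
We have $4(n-3)\geqslant112$ and $\omega\geqslant0$. So Lemma~\ref{lem:square} and Proposition~\ref{prop:final} give \eqref{eq:goal} with $\lambda=(n-2)/84$. By Lemma~\ref{lem:reduction},
\[
\kappa_n^2\geqslant\frac{n-2}{168n(n-1)+n-2}\geqslant\frac1{196n}.
\]
The group $\SAut(F_n)$ has index $2$ in $\Aut(F_n)$, and $\Out(F_n)$ is a quotient. Property~(T) passes to finite-index subgroups and to quotients \cite[Chapter~1]{BHV}.
\end{proof}

\subsection{The remaining ranks}

\begin{rmk}\label{rmk:remaining}
All our lemmas, and Proposition~\ref{prop:msmall}, hold for $n\geqslant4$. The restriction on the rank arises when we combine them. The term $3/(n-3)$ in Proposition~\ref{prop:msmall} has to be smaller than $1/9$, which requires $n\geqslant31$.

By Lemmas~\ref{lem:reduction} and~\ref{lem:square}, a uniform positive lower bound on $\alpha+12\omega$ would give property~(T) for all $n\geqslant6$ at once. Such a bound is true. In \cite{KKN} the element $\Adj_5+3\Op_5-1.37\Delta_5$ is certified by computer to be a sum of squares, and evaluating it on $v$ gives
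\[
480\,\alpha+3\cdot1920\,\omega\geqslant1.37\cdot40.
\]
Thus this one certificate suffices for their whole theorem, with no appeal to \cite{KNO} for $n=6$. We have not been able to prove such a bound by hand.
\end{rmk}

\begin{thebibliography}{KKN}

\bibitem[BHV]{BHV}
B.~Bekka, P.~de la Harpe and A.~Valette, \emph{Kazhdan's property (T)}, New Mathematical Monographs 11, Cambridge University Press, 2008.

\bibitem[GL]{GL}
F.~Grunewald and A.~Lubotzky, \emph{Linear representations of the automorphism group of a free group}, Geom. Funct. Anal. \textbf{18} (2009), 1564--1608.

\bibitem[KKN]{KKN}
M.~Kaluba, D.~Kielak and P.~W.~Nowak, \emph{On property (T) for $\Aut(F_n)$ and $\mathrm{SL}_n(\Z)$}, Ann. of Math. (2) \textbf{193} (2021), 539--562; arXiv:1812.03456.

\bibitem[KNO]{KNO}
M.~Kaluba, P.~W.~Nowak and N.~Ozawa, \emph{$\Aut(\mathbb F_5)$ has property (T)}, Math. Ann. \textbf{375} (2019), 1169--1191.

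\bibitem[LP]{LP}
A.~Lubotzky and I.~Pak, \emph{The product replacement algorithm and Kazhdan's property (T)}, J. Amer. Math. Soc. \textbf{14} (2001), 347--363.

\bibitem[MKS]{MKS}
W.~Magnus, A.~Karrass and D.~Solitar, \emph{Combinatorial group theory}, Interscience, 1966.

\bibitem[McC]{McC}
J.~McCool, \emph{A faithful polynomial representation of $\Out F_3$}, Math. Proc. Cambridge Philos. Soc. \textbf{106} (1989), 207--213.

\bibitem[Ni1]{N1}
M.~Nitsche, \emph{Computer proofs for Property (T), and SDP duality}, arXiv:2009.05134.

\bibitem[Ni2]{N2}
M.~Nitsche, \emph{A computer-free property (T) proof for high-rank $\Aut(F_n)$}, Bull. Lond. Math. Soc. \textbf{58} (2026), no.~4, article 70334; arXiv:2312.13917.

\bibitem[Oza]{Oz}
N.~Ozawa, \emph{Noncommutative real algebraic geometry of Kazhdan's property (T)}, J. Inst. Math. Jussieu \textbf{15} (2016), 85--90.

\bibitem[SS]{SS}
R.~Sauer and E.~Schesler, \emph{Higher Brin--Thompson groups are Kazhdan}, with an appendix by F.~Fournier-Facio, arXiv:2610.09524.

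\end{thebibliography}

\end{document}
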